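\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\vep}{\varepsilon}
\newcommand{\lsm}{\lesssim}
\newcommand{\Br}{\operatorname{Br}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}
\title{A logarithmic decoupling inequality for the moment curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We replace the factor $\delta^{-\vep}$ in $\ell^4L^{12}$ decoupling for the cubic moment curve by $(\log 1/\delta)^{1/12+\vep}$. The proof works in every dimension and for every $\ell^q$ with $q>2$, and there is no loss away from the critical exponent. Consequently Vinogradov's mean value theorem holds with a single logarithm at the critical exponent and with no loss below it.
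\end{abstract}
\maketitle

\section{Introduction}

Let $k\ge2$, and write $\gamma(t)=(t,t^2,\dots,t^k)$, $e(z)=e^{2\pi iz}$ and $p=p_k=k(k+1)$. To an interval $I$ with center $c_I$ attach the box
\[
\U_I:=\Big\{\gamma(c_I)+\sum_{j=1}^k\eta_j\frac{\gamma^{(j)}(c_I)}{j!}:\ |\eta_j|\le(|I|/2)^j\Big\},
\]
which contains $\gamma(I)$. Let $\cP_N$ consist of the $N$ intervals of equal length that make up $[0,1]$. Throughout, $f=\sum_{\theta\in\cP_N}f_\theta$, where $f_\theta$ has Fourier support in $\U_\theta$. We study the least constant in the inequality
\[
\|f\|_{L^r(\R^k)}\le D_k(N;q,r)\Big(\sum_{\theta\in\cP_N}\|f_\theta\|_{L^r(\R^k)}^q\Big)^{1/q}.
\]

\begin{thm}\label{main}
For $k\ge2$, $q>2$, $\vep>0$ and $N\ge2$,
\[
D_k(N;q,r)\lsm N^{\frac12-\frac1q}\times
\begin{cases}
1,&2<r<p,\\
(\log N)^{\frac1p+\vep},&r=p,\\
N^{\frac12-\frac p{2r}},&p<r<\infty.
\end{cases}
\]
\end{thm}

Guo, Li and Yung \cite{GLY} proved $D(\delta)\lsm\delta^{-1/4-\vep}$ for the $\ell^4L^{12}$ decoupling constant $D(\delta)$ of the extension operator of $(t,t^2,t^3)$. Since $D(\delta)\le D_3(\delta^{-1};4,12)$, Theorem \ref{main} improves this to
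\[
D(\delta)\lsm\delta^{-1/4}\big(\log(1/\delta)\big)^{1/12+\vep}.
\]
Weyl sums show that the powers of $N$ in Theorem \ref{main} are optimal. Behind the theorem is a weak-type bound at the critical exponent with no loss at all.

\begin{thm}\label{weak}
Let $q>2$. Suppose that $\|f_\theta\|_\infty\le a_\theta$ and $\|f_\theta\|_2^2\le\mu a_\theta^2$ for every $\theta$. Then for all $\alpha>0$,
\[
\big|\{|f|>\alpha N^{\frac12-\frac1q}\|a\|_{\ell^q}\}\big|\lsm\alpha^{-p}\mu .
\]
\end{thm}

\begin{coro}\label{vmvt}
For $k\ge2$ and $N\ge2$,
\[
\int_{[0,1]^k}\Big|\sum_{n=1}^Ne(x_1n+\dots+x_kn^k)\Big|^r\,dx\lsm
\begin{cases}
N^{r/2},&2\le r<k(k+1),\\
N^{r/2}\log N,&r=k(k+1).
\end{cases}
\]
\end{coro}

With an extra factor $N^\vep$, this is the main conjecture in Vinogradov's mean value theorem. It was proved by Wooley \cite{Woo16} for $k=3$ and by Bourgain, Demeter and Guth \cite{BDG} for all $k$; see also \cite{Woo19,GLYZK}. Below the critical exponent, the bound without $N^\vep$ was known for $r\le2k+2$ \cite{VW}. For $k=2$ the logarithm is necessary \cite{Bou93}.

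For $q=2$ we obtain a weaker bound. Write $D_k(N):=D_k(N;2,p_k)$.

\begin{thm}\label{elltwo}
For $k\ge3$ and $N\ge3$,
\[
\log D_k(N)\lsm1+(\log N)^{1-\frac1{k-1}}(\log\log N)^{\frac1{k-1}}.
\]
\end{thm}

The best earlier critical bound that we know for $k\geq3$ is Schippa's estimate $\log D_3(N)\lsm\log N/\log\log N$ \cite{Sch}. Much more is known for the parabola. Guth, Maldague and Wang \cite{GMW} proved $D_2(N)\lsm(\log N)^C$. Deng, Fan, Guo, Guo and Luo \cite{DFGGL} found the sharp discrete restriction estimate; see also \cite{LY}. Du \cite{Du} proved a weak-type $\ell^2$ inequality similar in form to Theorem \ref{weak}, and $D_2(N)\sim(\log N)^{1/6}$ is shown in \cite{SL}. Our results are therefore new only for $k\ge3$. In that range we do not obtain a logarithmic bound for $q=2$, and we do not decide whether any logarithm is needed at $r=p$.

The first half of the proof is a high--low argument with pruning, a method due to \cite{GMW}. The combination of multilinear restriction with cone decoupling for the high part comes from Guth and Maldague's treatment of the cubic curve \cite{GM}. We replace repeated pruning by a concave truncation of the square function, and run the argument in all dimensions. We also use the broad--narrow decomposition of Bourgain and Guth \cite{BG}. This half loses a small power of the number of scales involved. The second half confines that loss to a short range of scales. If a typical wave packet meets about $L$ peaks of $f$, then a counting lemma for polynomials shows that, at a frequency scale coarser by a factor $L^{O(1)}$, each wave packet essentially meets only one cluster of peaks. We then lose $L^{o(1)}$, and gain a fixed power of $L$, either from the high--low argument or from Drury's restriction theorem.

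\medskip
{\bf Organization of paper.} Section \ref{sec:main} sets up the objects we use and states two key estimates, Lemmas \ref{gain} and \ref{key}. Their proofs occupy Sections \ref{sec:hl} and \ref{sec:mult}. The theorems are deduced in Section \ref{sec:boot}.

\medskip
{\bf Notation.} Implicit constants may depend on $k$, on the Lebesgue exponents and on the auxiliary parameters $\vep$ and $S$, but never on a scale or a function. Positive constants $c,C$ that appear in exponents depend only on $k$ and $q$. We write $CI$ for the concentric dilate of $I$, $\cP_R(I)$ for the members of $\cP_R$ inside $I$, and $f_I:=\sum_{\theta\subset I}f_\theta$. The interval of $\cP_N$ containing $t$ is $\theta(t)$. A subset of $\R^k$ is \emph{separated} if its points are at mutual distance at least $1$.

\section{Main quantities and their properties}\label{sec:main}

Identify $\xi\in\R^k$ with the linear functional on polynomials given by $\xi(1)=1$ and $\xi(t^j)=\xi_j$. Then
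\[
\U_I=\{\xi:|\xi((t-c_I)^j)|\le(|I|/2)^j\text{ for }1\le j\le k\}.
\]
In particular $\xi_1\in I$ on $\U_I$, and the binomial theorem gives $\U_J\subset\U_I$ for $J\subset I$. An affine change of $t$ induces an affine change of $\xi$ that takes boxes to boxes. We call this \emph{rescaling}. It shows that $D_k(N;q,r)$ is nondecreasing in $N$. We may therefore take $N$, and all the scales $K,L,Q,R,\dots$ below, to be powers of two. It also shows that decoupling for the boxes $\U_\tau$ implies decoupling for the boxes $\U_{C\tau}$, since the intervals $C\tau$ split into $C$ families of consecutive intervals. We will use the theorem of \cite{BDG} (see \cite{GLYZK} for the formulation with boxes), which after interpolation reads
\begin{equation}\label{bdg}
D_k(N;2,r)\lsm N^\vep\qquad(2\le r\le p_k).
\end{equation}

Put
\[
\|x\|_I:=|I|\sup_{t\in I}|x\cdot\gamma'(t)|,\qquad T_I:=\{x:\|x\|_I\le1\}.
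\]
The body $T_I$ is comparable to the polar of $\U_I-\gamma(c_I)$, and $|T_I|\sim|I|^{-p/2}$. For $J\subset I\subset[0,1]$ we have $\|x\|_J\le\frac{|J|}{|I|}\|x\|_I$ and $\|x\|_I\lsm|I||x|$. Fix weights
\[
w_I(x)\sim|T_I|^{-1}(1+\|x\|_I)^{-10p}
\]
of integral one, with Fourier support in $\U_I-\gamma(c_I)$. Then $w_J*w_I\lsm w_J$ for $J\subset I$. Indeed, this is clear at $x$ if $\|x\|_J\le2$. Otherwise $w_J(x-y)\lsm w_J(x)$ when $\|y\|_J\le\|x\|_J/2$, and $w_I(y)\lsm w_J(x)$ for the remaining $y$.

Let $\Pi_I$ be a smooth Fourier multiplier equal to $1$ on $\U_I$ and supported in $\U_{2I}$, with kernel $O(|T_I|^{-1}(1+\|x\|_I)^{-100p})$. Both $w_I$ and $\Pi_I$ are obtained from fixed models by rescaling. If $g$ has Fourier support in $\U_{2I}$, then $|g|^r\lsm|g|^r*w_I$ for $r\ge1$. Thus $u_I:=(|f_I|^2*w_I)^{1/2}$ satisfies
\begin{equation}\label{u}
|f_I|\lsm u_I,\qquad u_J^2*w_I\lsm u_J^2\quad(J\subset I),\qquad u_I(x+y)^2\lsm(1+\|y\|_I)^{10p}u_I(x)^2 .
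\end{equation}

Normalized $\ell^q$ norms increase with $q$, so we may assume $2<q\le2+1/k$. Given numbers $a_\theta\ge\|f_\theta\|_\infty$, define
\[
\Lambda_I:=(N|I|)^{\frac12-\frac1q}\Big(\sum_{\theta\subset I}a_\theta^q\Big)^{1/q},\qquad\Lambda:=\Lambda_{[0,1]}.
\]
If $I$ is cut into $M$ equal dyadic intervals $\tau$, then
\begin{equation}\label{Lam}
\sum_\tau\Lambda_\tau^q=M^{1-q/2}\Lambda_I^q,\qquad\sum_\tau\Lambda_\tau^2\le\Lambda_I^2,\qquad\sum_\tau\Lambda_\tau\le M^{1/2}\Lambda_I .
\end{equation}
Let $\vep>0$ be small, and put $p_*:=p-\vep$. We say that $f$ is \emph{$\mu$-regular} if
\[
\|f_I\|_r^r\le\mu\Lambda_I^r\quad\text{for all $r\in[2,p_*]$ and all dyadic $I$ with $|I|\ge1/N$.}
\]
A \emph{pruned sum at scale $K\le N$} is a function
\[
F=\sum_{\tau\in\cP_K}F_\tau,\qquad F_\tau=\Pi_\tau(1_{E_\tau}f_\tau),
\]
where the $E_\tau$ are measurable sets. We write $F_I:=\sum_{\tau\subset I}F_\tau$.

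\begin{lemma}\label{nogain}
If $f$ is $\mu$-regular and $F$ is a pruned sum at scale $K$, then $\|F_I\|_{p_*}\lsm(K|I|)^\vep\mu^{1/p_*}\Lambda_I$ for dyadic $I$ with $|I|\ge1/K$.
\end{lemma}
\begin{proof}
We have $\|F_\tau\|_{p_*}\lsm\mu^{1/p_*}\Lambda_\tau$. Now rescale, and apply \eqref{bdg} and \eqref{Lam}.
\end{proof}

The first key lemma gives a power saving when most wave packets have been removed.

\begin{lemma}\label{gain}
Let $f$ be $\mu$-regular. Let $F$ be a pruned sum at scale $K$ with $|E_\tau|\lsm\mu/L$ for all $\tau$, where $1\le L\lsm K^{p/2}$. If $0\le\Omega\lsm1$ and $\int\Omega\lsm K^{-p/2}\mu$, then
\[
\int|F|\,\Omega\lsm K^{C\vep}L^{-c}K^{(1-p)/2}\mu\Lambda .
\]
\end{lemma}

The second turns regularity into a critical estimate.

\begin{lemma}\label{key}
Suppose $\vep$ is small enough in terms of $k$ and $q$. Let $f$ be $\mu$-regular, let $X$ be a finite separated set, and put $\nu=\mu/\#X$. Then
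\[
\frac1{\#X}\sum_{x\in X}|f(x)|\lsm\Lambda\min(\nu^{1/2},\nu^{1/p},N^{1/2}).
\]
\end{lemma}

\section{The truncated square function}\label{sec:hl}

Put $s:=p_{k-1}=k(k-1)$, so that $p=2k+s$.

\subsection{Decoupling for a cone}
With $D_1=1$ and $C_0$ a large constant, define
\[
\mathcal C(R):=\inf_{M\ge2}M^{k-1}\big(C_0D_{k-1}(M)\big)^{1+\log R/\log M}.
\]
Taking $M$ to be a large constant and using \eqref{bdg}, we get $\mathcal C(R)\lsm R^\vep$. The next lemma is a quantitative form of the Pramanik--Seeger iteration \cite{PS}; compare \cite{BD,BGHS}.

\begin{lemma}\label{cone}
For $\tau\in\cP_R$, let $G_\tau$ have Fourier support in $(\U_\tau-\gamma(c_\tau))\cap\{|\xi_1|\ge1/(HR)\}$, where $H\geq1$ is an integer. Then
\[
\Big\|\sum_\tau G_\tau\Big\|_s\lsm H^2\,\mathcal C(R)\Big(\sum_\tau\|G_\tau\|_s^2\Big)^{1/2}.
\]
\end{lemma}
\begin{proof}
Let $d=k-1$ and fix $M$. Cut the range of $\xi_1$ into $O(HM^d)$ intervals $\lambda\cdot[1,1+M^{-d}]$, with $\lambda$ of either sign. The corresponding Fourier projections are uniformly bounded on $L^s$, so we may fix one. The frequencies are now differences, so we regard them as functionals with $\xi(1)=0$. Make the linear change of variables $\zeta(P):=\lambda^{-1}\xi(\int P)$, for polynomials $P$ of degree at most $d$. It places the Fourier support of $G_\tau$ in $\mathcal V_{H\tau}$, where
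\[
\mathcal V_I:=\{\zeta:\ \zeta(1)\in[1,1+M^{-d}],\ |\zeta((t-c_I)^j)|\le\zeta(1)(|I|/2)^j\text{ for }1\le j\le d\}.
\]
These sets are nested, and affine changes of $t$ permute them by linear maps. Split the intervals $H\tau$ into $H$ families of consecutive intervals.

It remains to show that decoupling $\mathcal V_I$ into $M$ equal parts costs at most $C_0D_d(M)$, since $1+\log R/\log M$ such steps suffice for each family. We may take $I=[0,1]$. For $J\in\cP_M$ and $\zeta\in\mathcal V_J$, replacing $\zeta(1)$ by $1$ while keeping $\zeta(t),\dots,\zeta(t^d)$ changes $\zeta((t-c_J)^j)$ by at most $M^{-d}$. Hence $(\zeta(t),\dots,\zeta(t^d))$ lies in the $d$-dimensional box $\U_{4J}$. Freeze the variable dual to $\zeta(1)$, decouple in the other $d$ variables, and apply Minkowski's inequality.
\end{proof}

\subsection{A high--low lemma}
Fix $\lambda>0$ and let $\Phi(v):=\min(v,\lambda\sqrt v)$. This function is increasing, concave and subadditive, and $\Phi(Cv)\le C\Phi(v)$ for $C\ge1$. The truncated square function is
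\[
\Psi_R:=\sum_{\tau\in\cP_R}\Phi(u_\tau^2)*w_\tau .
\]
Choose a Schwartz function $\phi$ on $\R$ with $\widehat\phi=1$ on $[-1,1]$ and $\widehat\phi=0$ off $[-2,2]$. Choose $\psi\ge|\phi|$ with $\psi(y)\sim(1+|y|)^{-20p}$ and with Fourier support in $[-1,1]$. Write $\phi_R=R^{-1}\phi(\cdot/R)$, and define $\psi_R$ likewise. We use $*_1$ for convolution in $x_1$.

\begin{lemma}\label{low}
Let $R\le R'\le N$. Uniformly in $\lambda$,
\begin{enumerate}
\item[(a)] $\Psi_R\sim\sum_\tau\Phi(u_\tau^2)$, and $\Psi_R(x+y)\sim\Psi_R(x)$ for $|y|\lsm R$;
\item[(b)] $\Psi_R\lsm(R'/R)\Psi_{R'}$;
\item[(c)] $|\Psi_R*_1\phi_{R'}|\lsm\Psi_{R'}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Jensen's inequality and \eqref{u} give
\begin{equation}\label{jensen}
\Phi(u_\sigma^2)*w_\tau\lsm\Phi(u_\sigma^2)\qquad(\sigma\subset\tau).
\end{equation}
With the last estimate in \eqref{u}, this proves (a). Let $\sigma$ range over $\cP_{R'}(\tau)$. Then
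\begin{equation}\label{split}
u_\tau^2\lsm\frac{R'}R\sum_\sigma u_\sigma^2,\qquad|f_\tau|^2*_1\psi_{R'}\lsm\sum_\sigma|f_\sigma|^2*_1\psi_{R'}\lsm\sum_\sigma u_\sigma^2 .
\end{equation}
The first estimate is Cauchy--Schwarz. The second holds because $(f_\sigma\overline{f_{\sigma'}})*_1\psi_{R'}=0$ unless $\sigma$ and $\sigma'$ are within distance $1/R'$. Subadditivity now gives (b). For (c), use Jensen's inequality again:
\[
\Phi(u_\tau^2)*w_\tau*_1\psi_{R'}\lsm\Phi\big((|f_\tau|^2*_1\psi_{R'})*w_\tau\big)\lsm\sum_\sigma\Phi(u_\sigma^2).\qedhere
\]
\end{proof}

Let $F$ be a pruned sum at scale $K$, and let $K_0\le K$. Define
\[
\Br F:=\max_{J_1,\dots,J_k}\ \min_i|F_{J_i}|,
\]
where the $J_i\in\cP_{K_0}$ are at mutual distance at least $1/K_0$, and an empty maximum is zero. Any $2k$ intervals of $\cP_{K_0}$ include such a $k$-tuple, so
\begin{equation}\label{bn}
|F|\le2k\max_{J\in\cP_{K_0}}|F_J|+K_0\Br F .
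\end{equation}

\begin{lemma}\label{ball}
Let $K\le R\le N$. Let $B$ be a cube of side $R$, and suppose $\Psi_R(x_0)\le\beta$ for some $x_0\in B$. If $\alpha\ge C\beta/\lambda$ for a large constant $C$, then
\[
|\{x\in B:\Br F(x)>\alpha\}|\lsm K_0^C(\beta/\alpha^2)^k|B| .
\]
\end{lemma}
\begin{proof}
Let $\omega=|\eta|^2\ge1_B$, where $\eta$ is a Schwartz function adapted to $B$ with Fourier support in the ball of radius $1/R$. Fix $J_1,\dots,J_k$. Suppose that $K_0\le\rho\le R$, and that $g_\sigma$ has Fourier support in $\U_{2\sigma}$ for $\sigma\in\cP_\rho$. Then
\begin{equation}\label{orth}
\int\omega\prod_i\Big|\sum_{\sigma\subset J_i}g_\sigma\Big|^2\lsm K_0^C\int\omega\prod_i\sum_{\sigma\subset J_i}|g_\sigma|^2 .
\end{equation}
Indeed, let $t_i,t_i'\in J_i$ satisfy $|\sum_i\gamma(t_i)-\sum_i\gamma(t_i')|\lsm1/\rho$. Newton's identities give $\prod_j|t_i'-t_j|\lsm1/\rho$, and so $|t_i'-t_i|\lsm K_0^{k-1}/\rho$. The Fourier supports of the products $\eta\prod_ig_{\sigma_i}$ therefore have overlap $O(K_0^C)$, and \eqref{orth} follows from Plancherel's theorem.

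Call $\sigma\in\cP_R$ small if $u_\sigma(x_0)\le\lambda$, and large otherwise. Let $f_\tau'$ be the sum of the $f_\sigma$ over small $\sigma\subset\tau$, and let $F'=\sum_\tau\Pi_\tau(1_{E_\tau}f'_\tau)$. On $B$ we have
\[
|F_J-F_J'|\lsm\sum_{\sigma\text{ large}}u_\sigma(x_0)\lsm\beta/\lambda ,
\]
so $|F_J-F'_J|\le\alpha/2$ there. Applying \eqref{orth} with $\rho=K$ gives
\[
\int\omega\prod_i|F'_{J_i}|^2\lsm K_0^C\sum_{\tau_i\in\cP_K(J_i)}\int\omega\prod_i\big(|f'_{\tau_i}|^2*w_{\tau_i}\big).
\]
Expand the convolutions, and apply \eqref{orth} with $\rho=R$ to the translates of the $f'_{\tau_i}$. By \eqref{u}, the result is
\[
\lsm K_0^C\int\omega\Big(\sum_{\sigma\text{ small}}u_\sigma^2\Big)^k\lsm K_0^C\beta^k|B| .
\]
Now use Chebyshev's inequality and sum over the $k$-tuples.
\end{proof}

\begin{lemma}[High--low]\label{hl}
Let $F$ be a pruned sum at scale $K$. Let $K_0\le K\le R_0<\dots<R_{j_0}\le N$, with $R_{j+1}\le HR_j$. Given $\alpha>0$ and $\beta\ge1$, put
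\[
\beta_j:=C_1^{j_0-j}\beta,\qquad\lambda:=C_1H\beta_0/\alpha,
\]
where $C_1$ is a large constant. Then for $s\le r\le2s$,
\begin{multline*}
\big|\{\Br F>\alpha,\ \Psi_{R_0}>\beta_0,\ \Psi_{R_{j_0}}\le\beta\}\big|\\
\lsm(K_0H\beta_0)^C\alpha^{r-s-p}\sum_{j<j_0}\mathcal C(R_j)^s\Big(\sum_{\tau\in\cP_{R_j}}\|f_\tau\|_r^{2r/s}\Big)^{s/2}.
\end{multline*}
\end{lemma}
\begin{proof}
For $x$ in the set, let $j<j_0$ be the last index with $\Psi_{R_j}(x)>\beta_j$. Let $B$ be the dyadic cube of side $R_j$ containing $x$. By Lemma \ref{low}, throughout $B$ we have
\[
\beta_j\lsm\Psi_{R_j}\lsm H\beta_0,\qquad|\Psi_{R_j}*_1\phi_{R_{j+1}}|\lsm\beta_j/C_1 ,
\]
with constants independent of $C_1$. Hence $G:=\Psi_{R_j}-\Psi_{R_j}*_1\phi_{R_{j+1}}\gtrsim1$ on $B$. The cubes arising from a given $j$ thus have total volume $O(\|G\|_s^s)$.

Write $G=\sum_{\tau\in\cP_{R_j}}G_\tau$ in the obvious way. The $G_\tau$ satisfy the hypothesis of Lemma \ref{cone}. Since $\Phi(u^2)\le\lambda^{2-r/s}u^{r/s}$, they also satisfy $\|G_\tau\|_s\lsm\lambda^{2-r/s}\|f_\tau\|_r^{r/s}$. By Lemma \ref{ball}, the set $\{\Br F>\alpha\}$ fills a proportion $O((K_0H\beta_0)^C\alpha^{-2k})$ of each cube. The total power of $\alpha$ is $-2k-2s+r=r-s-p$.
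\end{proof}

\subsection{The proof of Lemma \ref{gain}}
Normalize $\Lambda=1$. We first control $\Psi_R$ when $R$ is very large.

\begin{lemma}\label{tail}
There is a constant $\beta\ge1$, independent of $\lambda$, such that $\Psi_N\le\beta$ everywhere and $|\{\Psi_R>\beta\}|\lsm\mu R^{-(2-4/q)}$ for $R\le N$.
\end{lemma}
\begin{proof}
We have $\Psi_R\lsm g:=\sum_{\tau\in\cP_R}u_\tau^2$. For $R=N$ this gives $\Psi_N\lsm\sum a_\theta^2\le1$. In general,
\[
g=g*_1\phi_N+\sum_{R\le\rho<N}g*_1(\phi_\rho-\phi_{2\rho}),
\]
with $\rho$ dyadic. The first term is $O(1)$ by \eqref{split}. In the term indexed by $\rho$, expand $|f_\tau|^2=\sum f_\sigma\overline{f_{\sigma'}}$ over $\sigma,\sigma'\in\cP_\rho(\tau)$. Only pairs within distance $2/\rho$ contribute. Their contributions have Fourier support where $|\xi_1|\sim1/\rho$ and $|\xi_2-2c_\sigma\xi_1|\lsm\rho^{-2}$, and these sets have bounded overlap. The squared $L^2$ norm of this term is therefore
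\[
\lsm\sum_{\sigma\in\cP_\rho}\|f_\sigma\|_4^4\le\mu\Big(\sum_\sigma\Lambda_\sigma^q\Big)^{4/q}=\mu\rho^{-(2-4/q)}.
\]
Sum the norms over $\rho$, and apply Chebyshev's inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{gain}]
Replacing $L$ by $\min(L,K)$ only changes $c$, so assume $L\le K$. Let
\[
A\sim L^{1/(4p)},\qquad K_0\sim L^{\delta_0},\qquad\alpha=K^{1/2}L^{-\delta},
\]
where $A$ and $K_0$ are powers of two not exceeding $K$. Here $\delta_0$ is small in terms of $k$ and $q$, and $\delta$ is small in terms of $\delta_0$, $k$ and $q$. We claim that
\begin{equation}\label{level}
|\{|F|>\alpha\}|\lsm L^{-c}V,\qquad V:=K^{C\vep-p/2}\mu .
\end{equation}
This suffices, because
\[
\int|F|\,\Omega\lsm\alpha\int\Omega+\|F\|_{p_*}|\{|F|>\alpha\}|^{1/p_*'},
\]
and $\|F\|_{p_*}$ is bounded by Lemma \ref{nogain}.

By \eqref{bn}, if $|F|>\alpha$, then either $|F_J|>\alpha/(4k)$ for some $J\in\cP_{K_0}$, or $\Br F>\alpha':=\alpha/(2K_0)$. By Lemma \ref{nogain} and \eqref{Lam}, the first alternative holds on a set of measure
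\[
\lsm K^{C\vep}\alpha^{-p_*}\mu\sum_J\Lambda_J^{p_*}\lsm L^{p\delta}K_0^{-(q/2-1)}V .
\]

For the second alternative, let $R_0=\min(KA,N)$ and $R_{j_0}=\min(K^{C_2},N)$, where $C_2\ge2$ is an integer with $C_2(2-4/q)\ge p$. Insert $O(1/\vep)$ scales between them, with ratios at most $H\sim K^\vep$. Take $\beta$ from Lemma \ref{tail}, and define $\beta_0$ and $\lambda$ as in Lemma \ref{hl} for the level $\alpha'$. Then $\beta_0\lsm1$. There are three cases.

\emph{Case 1: $\Psi_{R_{j_0}}>\beta$.} By Lemma \ref{tail}, this set has measure $O(K^{-p}\mu)=O(L^{-1}V)$.

\emph{Case 2: $\Psi_{R_{j_0}}\le\beta$ and $\Psi_{R_0}>\beta_0$.} This can occur only if $j_0\geq1$, in which case $R_0=KA$. Apply Lemma \ref{hl} with $r=qs/2$, which lies in $(s,2s]$ and is less than $p_*$. Regularity and \eqref{Lam} give
\[
\Big(\sum_{\tau\in\cP_{R_j}}\|f_\tau\|_r^{2r/s}\Big)^{s/2}\le\mu\Big(\sum_\tau\Lambda_\tau^q\Big)^{s/2}=\mu R_j^{-(r-s)/2}.
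\]
Since $\alpha'^2/R_j\le1/A$, the measure in this case is $O(K_0^CL^{p\delta}A^{-(r-s)/2}V)$.

\emph{Case 3: $\Psi_{R_0}\le\beta_0$.} Put
\[
f_\tau'=\sum_{\sigma\in\cP_{R_0}(\tau)}1_{\{u_\sigma\le\lambda\}}f_\sigma,\qquad F'=\sum_{\tau\in\cP_K}\Pi_\tau(1_{E_\tau}f_\tau').
\]
By \eqref{jensen}, $|F-F'|\lsm\Psi_{R_0}/\lambda$, so $|F-F'|\le\alpha/2$ in this case. Also $|f'_\tau|\lsm A\lambda$, so \eqref{bdg} yields
\[
\|F'\|_p\lsm K^{\frac12+\vep}A\lambda(\mu/L)^{1/p}\lsm K^{C\vep}AK_0L^\delta(\mu/L)^{1/p}.
\]
The measure in this case is therefore $O((AK_0L^{2\delta})^pL^{-1}V)$.

By the choice of $A$, $\delta_0$ and $\delta$, each of the four bounds saves a fixed power of $L$. This proves \eqref{level}.
\end{proof}

\section{The multiplicity function}\label{sec:mult}

We turn to Lemma \ref{key}, and normalize $\Lambda=1$. Since $f$ has Fourier support in a fixed ball, $\sum_X|f|^2\lsm\|f\|_2^2\le\mu$. Also $|f|\le N^{1/2}$. We may thus assume $1\le\nu\le N^{p/2}$. Choose a power of two $Q\in[1,N]$ with
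\[
Q^{p/2}\#X\sim\mu .
\]
We must show that $\sum_X|f|\lsm Q^{1/2}\#X$. In this section $\tau$ ranges over $\cP_Q$. For any interval $\sigma$, the multiplicity function is
\[
n_\sigma(z):=|T_\sigma|\sum_{x\in X}w_\sigma(z-x)\sim\sum_{x\in X}(1+\|z-x\|_\sigma)^{-10p}.
\]
Note that $\int n_\tau\sim\mu$ and $n_\tau\lsm Q^{p/2}$.

Let $L\ge1$, and let $F$ be a pruned sum at scale $Q$ with $n_\tau\le L$ on $E_\tau$. Put $v_\tau:=((1_{E_\tau}|f_\tau|^2)*w_\tau)^{1/2}$. Then $|F_\tau|\lsm v_\tau$, and
\[
\sum_\tau\sum_{x\in X}v_\tau(x)^2\lsm L\sum_\tau|T_\tau|^{-1}\|f_\tau\|_2^2\lsm L\#X .
\]
So for any set $\mathcal E$ of at most $\varphi Q\#X$ pairs $(x,\tau)$,
\begin{equation}\label{trivial}
\sum_{(x,\tau)\in\mathcal E}v_\tau(x)\lsm(\varphi L)^{1/2}Q^{1/2}\#X .
\end{equation}
We call a quantity \emph{negligible} if it is $O(L^{-1/2}Q^{1/2}\#X)$.

\subsection{A counting lemma}

\begin{lemma}\label{count}
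Let $x\in\R^k$ and $R\le\rho\le Q$. There are $O(L^2(R/\rho)^{1/(k-1)}R)$ intervals $I\in\cP_R$ with both of the following properties:
\begin{enumerate}
\item[(i)] $n_\tau(x)\le L^2$ for some $\tau\subset I$;
\item[(ii)] some $y\in X$ satisfies $\|y-x\|_I\le2$ and $|y-x|>\rho$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $y\in X$ with $|y-x|>\rho$, let $P_y(t)=(y-x)\cdot\gamma'(t)$. This polynomial has degree at most $k-1$, and $\sup_{[0,1]}|P_y|>c_0\rho$ for a constant $c_0>0$. We may assume $2R<c_0\rho$. Consider the pairs $(y,J)$ in which $J$ is a component of $\{t\in[0,1]:|P_y(t)|\le c_0\rho\}$, and $J$ contains some $\tau$ with $n_\tau(x)\le L^2$.

Every $I$ being counted lies in $J\cap\{|P_y|\le2R\}$ for one of these pairs. Since $J\ne[0,1]$, we have $\sup_J|P_y|=c_0\rho$. The Remez inequality then gives
\[
|J\cap\{|P_y|\le2R\}|\lsm(R/\rho)^{1/(k-1)}|J| .
\]
It therefore suffices to prove that each $t\in[0,1]$ lies in $J$ for $O(L^2)$ pairs $(y,J)$.

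Among the pairs with $t\in J$, choose one with the shortest interval $J_0$. Take $\tau_0\subset J_0$ with $n_{\tau_0}(x)\le L^2$. For each of these pairs $\tau_0\subset3J$, and on $3J$ we have $|P_y|\lsm\rho\le Q$. Hence $\|y-x\|_{\tau_0}\lsm1$. The pairs have distinct points $y$, so their number is $O(n_{\tau_0}(x))=O(L^2)$.
\end{proof}

\subsection{Reduction to clean pairs}\label{sec:clean}
Let $S$ be a large integer. Assume that $L$ is large and that $Q\ge L^{4kS}$. For $0\le i\le S$, put $\rho_i=QL^{-4ki}$. Let $m_i(x)$ be the number of points of $X$ in the dyadic cube of side $\rho_i$ containing $x$. We discard the points $x\in X$ with $m_0(x)>L^3$. They satisfy $n_\tau(x)>L^2$ for every $\tau$.

For each remaining $x$, take the first $i\ge1$ with $m_{i-1}(x)\le L^{3/S}m_i(x)$. Such an $i\le S$ exists. Select the cube $B$ of side $\rho_i$ that contains $x$. All points of $X\cap B$ select the same cube, so the selected cubes are disjoint. For dyadic $m\le L^3$, let $\mathcal B_{i,m}$ be the family of selected cubes of side $\rho_i$ with $m\le\#(X\cap B)<2m$. Fix a point $x_B\in X\cap B$ in each.

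With $B\in\mathcal B_{i,m}$ we associate the scale $R=L\rho_i$, and we put $K=Q/R\in[L,L^{4kS}]$. For $I\in\cP_R$, the pair $(B,I)$ is
\begin{itemize}
\item \emph{heavy} if $n_\tau(x_B)>L^2$ for every $\tau\subset I$;
\item \emph{exceptional} if it is not heavy, and some $y\in X$ has $\|y-x_B\|_I\le2$ and $|y-x_B|>\rho_{i-1}$;
\item \emph{clean} otherwise.
\end{itemize}
Given $h:X\to\mathbb C$ with $|h|\le1$, and $Z\subset X$, write
\[
b_Z(t):=\sum_{x\in Z}h(x)e(x\cdot\gamma(t)),\qquad b_B:=b_{X\cap B}.
\]
For a family $\mathcal G$ of pairs, put
\[
\Sigma(\mathcal G):=\sum_{(B,I)\in\mathcal G}|F_I(x_B)|\,\frac1{|I|}\int_I|b_B(t)|\,dt .
\]

\begin{lemma}\label{reduce}
Let $\mathcal G_{i,m}$ be the family of clean pairs with $B\in\mathcal B_{i,m}$. Then $|\sum_XhF|$ is at most $\sum_{i,m}\Sigma(\mathcal G_{i,m})$ plus a negligible quantity.
\end{lemma}
\begin{proof}
Suppose $n_\tau(x)\gtrsim L^2$. For $z\in E_\tau$ we have $n_\tau(z)\le L$, and so $(1+\|x-z\|_\tau)^{10p}\gtrsim L$. The decay of the kernel of $\Pi_\tau$ then gives $|F_\tau(x)|\lsm L^{-1}v_\tau(x)$. By \eqref{trivial} with $\varphi=1$, the discarded points and the heavy pairs contribute a negligible amount.

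We have $\rho_{i-1}/R=L^{4k-1}$, so by Lemma \ref{count} each $B$ belongs to $O(L^{-2}R)$ exceptional pairs. These are negligible by \eqref{trivial} with $\varphi\sim L^{-2}$.

Finally, let $t\in I$ and $\tau\subset I$. The function $e(-x\cdot\gamma(t))F_\tau(x)$ has gradient $O(v_\tau/R)$. Since $B$ has side $R/L$, for $x\in B$ we get
\[
F_I(x)=e((x-x_B)\cdot\gamma(t))F_I(x_B)+O\Big(L^{-1}\sum_{\tau\subset I}v_\tau(x)\Big).
\]
Multiply by $h(x)$, sum over $x\in X\cap B$, and average over $t\in I$. The error terms are negligible by \eqref{trivial}.
\end{proof}

Fix $i$, $m$ and $I$. A translate of $T_I$ contains $O(L^{3/S})$ points $x_B$ with $(B,I)\in\mathcal G_{i,m}$. Indeed, by cleanness these points are within $\rho_{i-1}$ of each other, so they lie in $O(1)$ dyadic cubes of side $\rho_{i-1}$. Each of those cubes holds at most $2L^{3/S}m$ points of $X$, and hence at most $2L^{3/S}$ members of $\mathcal B_{i,m}$. It follows that
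\begin{equation}\label{overlap}
\Omega_I:=|T_I|\sum_{B:(B,I)\in\mathcal G_{i,m}}w_I(x_B-\cdot)\quad\text{satisfies}\quad\Omega_I\lsm L^{3/S},\quad\int\Omega_I\lsm K^{-p/2}\mu .
\end{equation}

Put $\kappa:=3/S+CS\vep$, with $C$ large. By \eqref{overlap} and Lemma \ref{nogain},
\[
\Big(\sum_{B:(B,I)\in\mathcal G_{i,m}}|F_I(x_B)|^{p_*}\Big)^{1/p_*}\lsm L^\kappa K^{1/2}(\#X)^{1/p_*}\Lambda_I .
\]
Let $I(t)\in\cP_R$ be the interval containing $t$, and let $\ell(t):=R^{1/2}\Lambda_{I(t)}$. By \eqref{Lam}, $\|\ell\|_{L^q[0,1]}=1$. For any $\mathcal G\subset\mathcal G_{i,m}$, H\"older's inequality in $B$ gives
\begin{equation}\label{holder}
\Sigma(\mathcal G)\lsm L^\kappa Q^{1/2}(\#X)^{1/p_*}\int_0^1\ell(t)\Big(\sum_{B:(B,I(t))\in\mathcal G}|b_B(t)|^{p_*'}\Big)^{1/p_*'}dt .
\end{equation}

\subsection{The proof of Lemma \ref{key}}
Drury's theorem \cite{Dru} says that $g\mapsto\int_0^1g(t)e(x\cdot\gamma(t))\,dt$ is bounded from $L^q[0,1]$ to $L^{p_0}(\R^k)$ when $p_0=pq'/2>p/2+1$. Our $q$ satisfies this condition. Since $q>2$, we also have $p_0<p$, so $1/p_0-1/p_*\ge c$ for small $\vep$. Sampling on a separated set and dualizing, we obtain
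\begin{equation}\label{drury}
\|b_Z\|_{L^{q'}[0,1]}\lsm(\#Z)^{1/p_0'}\le(\#Z)^{1/p_*'-c}\qquad(Z\subset X).
\end{equation}

Let $F^L$ be the pruned sum with $E_\tau=\{L/2<n_\tau\le L\}$ for dyadic $L\ge2$, and with $E_\tau=\{n_\tau\le1\}$ for $L=1$. Then $f=\sum_LF^L$, so Lemma \ref{key} follows from the next estimate.

\begin{lemma}\label{piece}
If $\vep$ is small enough, then $\sum_X|F^L|\lsm L^{-c}Q^{1/2}\#X$.
\end{lemma}
\begin{proof}
Bounded $L$ is covered by \eqref{trivial}. For large $L$ we have $|E_\tau|\lsm\mu/L$, and $F^L=0$ unless $L\lsm Q^{p/2}$.

If $Q<L^{4kS}$, apply Lemma \ref{gain} with $K=Q$ and $\Omega=\sum_{x\in X}w_{[0,1]}(x-\cdot)$. This gives the bound $L^{\kappa-c}Q^{1/2}\#X$.

Otherwise, choose $h$ with $hF^L=|F^L|$ and apply Lemma \ref{reduce}. We estimate $\Sigma=\Sigma(\mathcal G_{i,m})$ in two ways. First, use $|b_B|\le2m$, \eqref{overlap}, and Lemma \ref{gain} rescaled to $I$:
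\[
\Sigma\lsm m\sum_I|T_I|^{-1}\int|F_I^L|\,\Omega_I\lsm mL^{\kappa-c}K^{1/2}\#X\sum_I\Lambda_I\le mL^{\kappa-c}Q^{1/2}\#X .
\]
Second, $\mathcal B_{i,m}$ has at most $\#X/m$ members, and $q'\ge p_*'$. So \eqref{drury} and Minkowski's inequality give
\[
\Big\|\Big(\sum_{B\in\mathcal B_{i,m}}|b_B|^{p_*'}\Big)^{1/p_*'}\Big\|_{q'}\lsm m^{-c}(\#X)^{1/p_*'}.
\]
By \eqref{holder}, $\Sigma\lsm L^\kappa m^{-c}Q^{1/2}\#X$.

We may use the same $c\le1$ in both bounds, and it is independent of $S$ and $\vep$. Then $\min(mL^{-c},m^{-c})\le L^{-c^2/2}$. Choose $S$, and then $\vep$, so that $\kappa\le c^2/4$. Summing over the $O(S\log L)$ pairs $(i,m)$ completes the proof.
\end{proof}

\begin{rem}
The hypothesis $q>2$ supplies the gain in \eqref{drury}, as well as the gains in Section \ref{sec:hl}. At $q=2$, Drury's exponent $p_0$ equals $p$, and large clusters of peaks are no longer penalized.
\end{rem}

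\section{The bootstrap}\label{sec:boot}

\subsection{The proofs of Theorem \ref{weak} and Corollary \ref{vmvt}}
Let $W\ge1$ be the least constant for which $|\{|f|>\alpha\Lambda\}|\le W\alpha^{-p}\mu$ holds under the hypotheses of Theorem \ref{weak}, at all dyadic scales up to $N$. It is finite, because $\|f\|_2^2\le\mu\Lambda^2$ and $|f|\le N^{1/2}\Lambda$.

Take any such $f$. By rescaling, every dyadic $I$ with $|I|\geq 1/N$ satisfies
\[
|\{|f_I|>\alpha\Lambda_I\}|\le\mu\min(\alpha^{-2},W\alpha^{-p}).
\]
Integrating in $\alpha$ at $r=p_*$, and interpolating with $r=2$, shows that $f$ is $\mu'$-regular with $\mu'\sim W^{1-\vep/(p-2)}\mu$. By Lemma \ref{key}, a separated subset of $\{|f|>\alpha\Lambda\}$ has $O(\alpha^{-p}\mu')$ points. The unit balls around a maximal such subset cover the level set. Hence
\[
W\lsm W^{1-\vep/(p-2)},
\]
and so $W\lsm1$. This proves Theorem \ref{weak}. It also shows that such an $f$ is $O(\mu)$-regular for every fixed $\vep>0$.

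For the corollary, use the intervals of length $1/N$ centered at the points $n/N$. Take $f_\theta(x)=\eta(x/N^k)e(x\cdot\gamma(n/N))$, where $\eta$ is a Schwartz function with $|\eta|\ge1$ on $[0,1]^k$ and with Fourier support in a small ball about the origin. Then $a_\theta\sim1$ and $\mu\sim N^{k^2}$. By periodicity, Theorem \ref{weak} shows that the Weyl sum exceeds $\alpha N^{1/2}$ in modulus on a subset of $[0,1]^k$ of measure $O(\alpha^{-p})$. Integrate over $1\le\alpha\le N^{1/2}$. \qed

\subsection{Theorem \ref{main} for $r\ne p$}\label{sec:atoms}
We may assume $q\le r$. By treating alternate intervals separately and rescaling, we may also assume that $f_\theta$ has Fourier support in $\U_{\frac12\theta}$. Let $f_\theta^*$ be the decreasing rearrangement of $|f_\theta|$. For $j\in\mathbb Z$ put $a_{\theta,j}=f_\theta^*(2^j)$ and
\[
f^j:=\sum_\theta\Pi_{\frac12\theta}\big(1_{\{a_{\theta,j+1}<|f_\theta|\le a_{\theta,j}\}}f_\theta\big).
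\]
Then $f=\sum_jf^j$ and $\sum_j2^ja_{\theta,j}^r\sim\|f_\theta\|_r^r$. Each $f^j$ satisfies the hypotheses of Theorem \ref{weak}, with amplitudes $Ca_{\theta,j}$ and $\mu\sim2^j$. Let $\Lambda^j$ be the corresponding value of $\Lambda$. By Minkowski's inequality,
\begin{equation}\label{mink}
\Big(\sum_j2^j(\Lambda^j)^r\Big)^{1/r}\lsm N^{\frac12-\frac1q}\Big(\sum_\theta\|f_\theta\|_r^q\Big)^{1/q}.
\end{equation}

For $l\ge0$, let $\langle g\rangle_l$ be the supremum of $2^{-l}\sum_X|g|$ over separated sets $X$ with $\#X=2^l$. A set of measure greater than $C2^l$ contains such an $X$, so
\[
\|g\|_r^r\lsm\sum_{l\ge0}2^l\langle g\rangle_l^r .
\]
Lemma \ref{key} gives
\begin{equation}\label{conv}
2^{l/r}\langle f^j\rangle_l\lsm\chi(j-l)\,2^{j/r}\Lambda^j,\qquad\chi(n):=2^{-n/r}\min(2^{n/2},2^{n/p},N^{1/2}).
\end{equation}
The sum $\sum_n\chi(n)$ is $O(1)$ for $2<r<p$, is $O(\log N)$ for $r=p$, and is $O(N^{1/2-p/(2r)})$ for $r>p$. Young's inequality and \eqref{mink} now prove Theorem \ref{main} for $r\ne p$. They also prove it for $r=p$ with a loss of $\log N$.

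\subsection{The critical exponent}
Let $r=p$, $\bar q\in(q,p]$ and $\vep_0>0$, and let $N$ be large. We prove the theorem with $\bar q$ and $\vep_0$ in place of $q$ and $\vep$. This suffices, as $q$ may be arbitrarily close to $2$. Put
\[
\mathcal J_l:=\{j:0\le j-l\le\tfrac p2\log_2N\},\qquad\mathcal M_l:=N^{1/2}\Big\|\Big(\sum_{j\in\mathcal J_l}2^ja_{\theta(t),j}^p\Big)^{1/p}\Big\|_{L^{\bar q}[0,1]}.
\]
By \eqref{conv}, the terms with $j\notin\mathcal J_l$ can be summed with no loss. By Minkowski's inequality,
\[
\Big(\sum_l\mathcal M_l^p\Big)^{1/p}\lsm(\log N)^{1/p}N^{\frac12-\frac1{\bar q}}\Big(\sum_\theta\|f_\theta\|_p^{\bar q}\Big)^{1/\bar q}.
\]
So it is enough to show, for separated $X$ with $\#X=2^l$ and for $|h|\le1$, that
\begin{equation}\label{goal}
\Big|\sum_{j\in\mathcal J_l}\sum_Xhf^j\Big|\lsm(\log N)^{\vep_0}\,2^{l/p'}\mathcal M_l .
\end{equation}

We apply Section \ref{sec:mult} to each $f^j$, with scale $Q_j\sim2^{2(j-l)/p}$. Estimates from that section acquire a factor $\Lambda^j$, and
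\[
Q_j^{1/2}\Lambda^j\#X\lsm2^{l/p'}\mathcal M_l .
\]
Take $L\sim(\log N)^C$, with $C$ so large that negligible terms, and the pieces in Lemma \ref{piece} with multiplicity above $L$, can be summed over all $j\in\mathcal J_l$. Put $\Gamma=L^{k(4kS+3)}$. There are $O(\log L)$ indices with $Q_j\notin[\Gamma,N/\Gamma]$, and Lemma \ref{key} handles each of them. For the other indices, apply Lemma \ref{reduce} to the pruned sum with $E_\tau=\{n_\tau\le L\}$.

\emph{Removing stagnant pairs.} Fix $j$, write $Q=Q_j$, and normalize $\Lambda^j=1$. Call a clean pair $(B,I)$ \emph{stagnant} if $n_\sigma(x_B)\le L^3$ for some $\sigma\in\cP_{Q\Gamma}(I)$. Let $\sigma_1\in\cP_{QL^3}(I)$. The growth bound for polynomials of degree $k-1$ gives
\[
\|y\|_\sigma\le\Gamma^{-1}\|y\|_I\lsm\Gamma^{-1}(|I|/|\sigma_1|)^k\|y\|_{\sigma_1}\le\|y\|_{\sigma_1}.
\]
So $n_{\sigma_1}(x)\lsm L^3$ for $x\in X\cap B$. For a fixed $\sigma_1$, at most $O(L^3)$ points of $X$ with this property lie in any translate of $T_{\sigma_1}$. The sum of $u_{\sigma_1}^2$ over these points is thus
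\[
\lsm L^3|T_{\sigma_1}|^{-1}\mu\Lambda_{\sigma_1}^2\sim L^{3-3p/2}\Lambda_{\sigma_1}^2\#X .
\]
By \eqref{split}, $v_\tau^2\le u_\tau^2\lsm L^3\sum_{\sigma_1\subset\tau}u_{\sigma_1}^2$. Hence the sum of $v_\tau(x)^2$, over all $x\in X\cap B$ and $\tau\subset I$ with $(B,I)$ stagnant, is $O(L^{6-3p/2}\#X)=O(L^{-3}\#X)$. The term of $\Sigma$ indexed by $(B,I)$ is $O(\sum_{x\in X\cap B}\sum_{\tau\subset I}v_\tau(x))$. By Cauchy--Schwarz, the stagnant pairs are negligible. We call the other clean pairs \emph{active}.

\emph{Overlap between different $j$.} Let $(B,I)$ be active for $j$. Let $(B',I')$ be a pair for $j'$, where $Q_{j'}\ge\Gamma^2Q_j$. Suppose that $x\in X\cap B\cap B'$, and that $I$ and $I'$ share an interior point. Then $I'$ lies in some $\sigma\in\cP_{Q_j\Gamma}(I)$. Every $\tau'\in\cP_{Q_{j'}}(I')$ satisfies
\[
n_{\tau'}(x_{B'})\sim n_{\tau'}(x)\gtrsim n_\sigma(x)\sim n_\sigma(x_B)>L^3 ,
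\]
so $(B',I')$ is heavy.

Fix $i$ and $m$. Let $\mathcal A(t)$ be the set of $(j,B)$ such that $B$ has class $(i,m)$ for the index $j$, and $(B,I)$ is active for the interval $I\ni t$. We have shown that, for almost every $t$, each point of $X$ lies in $B$ for only $O(\log L)$ members of $\mathcal A(t)$.

\emph{Summation.} We use the Rademacher--Menshov decomposition. Order $X$ so that each dyadic cube in use meets it in a run of consecutive points. Each run is a disjoint union of dyadic blocks $Z$ of this ordering, with at most two of each size. By the overlap bound,
\[
Y(t):=\Big(\sum_{(j,B)\in\mathcal A(t)}|b_B(t)|^{p_*'}\Big)^{1/p_*'}\lsm\log L\sum_{v\ge0}\Big(\sum_{\#Z=2^v}|b_Z(t)|^{p_*'}\Big)^{1/p_*'}.
\]
Thus \eqref{drury} gives $\|Y\|_{\bar q'}\le\|Y\|_{q'}\lsm2^{l/p_*'}\log L$.

Now sum \eqref{holder} over $j$, with $\mathcal G$ the family of active pairs, and apply H\"older's inequality in $j$. Since $\#\mathcal J_l\lsm\log N$, the sum is
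\[
\lsm L^\kappa(\log N)^\vep\,2^{l/p_*-l/p}\int_0^1\Big(\sum_{j\in\mathcal J_l}2^j\ell_j(t)^p\Big)^{1/p}Y(t)\,dt .
\]
Here $\ell_j(t)^q$ is, up to a constant, $N^{q/2}$ times the average of $a_{\theta(\cdot),j}^q$ over an interval containing $t$. The Fefferman--Stein maximal inequality on $L^{\bar q/q}(\ell^{p/q})$ \cite{FS} therefore bounds the $L^{\bar q}$ norm of the first factor in the integrand by $O(\mathcal M_l)$. Summing over $i$ and $m$, we find that the active pairs contribute
\[
\lsm L^\kappa(\log L)^2(\log N)^\vep\,2^{l/p'}\mathcal M_l .
\]
Taking $S$ large and then $\vep$ small gives \eqref{goal}. This completes the proof of Theorem \ref{main}. \qed

\subsection{The proof of Theorem \ref{elltwo}}
Let $n=\log N$ be large, and put $\Theta=n^{1-\frac1{k-1}}(\log n)^{\frac1{k-1}}\ge\sqrt n$. We induct on $k$, starting from the bound $D_2(N)\lsm(\log N)^C$ of \cite{GMW}. The inductive hypothesis gives $D_{k-1}(N)\le e^{C\Theta}$. Choosing $\log M\sim\Theta$ in the definition of $\mathcal C$, it also gives
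\[
\log\mathcal C(N)\lsm\Theta+n(\Theta^{-1}\log n)^{\frac1{k-2}}=2\Theta .
\]

Let $f$ satisfy the hypotheses of Theorem \ref{weak}, with $\sum a_\theta^2=1$. Decoupling in the first $k-1$ variables shows that $\sum_\tau\|f_\tau\|_s^2\le e^{C\Theta}\mu^{2/s}$ at every scale. Apply Lemma \ref{hl} to $F=f$, with $r=s$, $K_0=K=R_0=H\sim e^{\sqrt n}$, $R_{j_0}=N$ and $j_0\lsm\sqrt n$. Take $\beta$ to be a constant with $\Psi_N\le\beta$. We obtain
\[
|\{\Br f>\alpha,\ \Psi_{R_0}>\beta_0\}|\le e^{C\Theta}\alpha^{-p}\mu .
\]
Where $\Psi_{R_0}\le\beta_0$, each $J\in\cP_{K_0}$ has $|f_J|\lsm\beta_0^{1/2}+\alpha/H$. The condition on $\Psi_{R_0}$ may therefore be dropped once $\alpha\ge C\beta_0^{1/2}=e^{O(\sqrt n)}$. Since $\|\Br f\|_2^2\le\mu$ and $\Br f\le N^{1/2}$, it follows that $\|\Br f\|_p\le e^{C\Theta}\mu^{1/p}$. By \eqref{bn},
\[
\|f\|_p\le2k\Big(\sum_{J\in\cP_{K_0}}\|f_J\|_p^2\Big)^{1/2}+e^{C\Theta}\mu^{1/p}\|a\|_{\ell^2}.
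\]
After rescaling, the same inequality applies with the same $K_0$ to every $f_I$ that has at least $K_0$ pieces. Iterate it $O(\sqrt n)$ times, and use the triangle inequality once fewer than $K_0$ pieces remain. This gives $\|f\|_p\le e^{C\Theta}\mu^{1/p}\|a\|_{\ell^2}$.

Consequently \eqref{conv} holds with $q=2$ and $r=p$, up to a factor $e^{C\Theta}$. The argument of Section \ref{sec:atoms} then yields $D_k(N)\lsm e^{C\Theta}\log N$. \qed

\end{document}
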